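\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\W}{\mathsf{W}}
\newcommand{\qe}{q_{\mathrm e}}
\newcommand{\ql}{q_{\mathrm l}}

\begin{document}

\title{Cubic tails for the endpoint of a directed polymer in a Poisson environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the endpoint of the $1+1$ dimensional directed polymer in Poisson white noise, a model with no known exact solution, has tails of order $e^{-cr^3}$ on the scale $T^{2/3}$. This holds at every temperature and throughout the range of moderate deviations. The constant $\frac43$ of the Airy$_2$ process gives an upper bound for every weight distribution of finite variance, and the lower bound matches it in the limit of high temperature. We prove analogous bounds for Kardar's cubic law for the fractional moments of the partition function.
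\end{abstract}

\maketitle

\section{Introduction}

We study a Brownian path which is rewarded for passing through the points of a Poisson process. Fix a positive random variable $\omega$ with $\ee\,\omega^2=1$ and a number $\beta>0$, which plays the role of inverse temperature. Scatter points in the plane according to a Poisson process of unit intensity, and give them independent \emph{weights} distributed as $\kappa=\beta\omega$. With $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, the \emph{point-to-point partition function} is
\begin{equation}\label{eq:Z}
Z(s,x;t,y)=\sum_{n\ge0}\ \sum_{s<t_1<\dots<t_n<t}\ \prod_{i=1}^n\kappa_i\prod_{i=0}^np_{t_{i+1}-t_i}(\xi_{i+1}-\xi_i).
\end{equation}
The inner sum runs over $n$-tuples of Poisson points $(t_i,\xi_i)$ with weights $\kappa_i$, and $(t_0,\xi_0)=(s,x)$, $(t_{n+1},\xi_{n+1})=(t,y)$. Thus $Z$ solves the stochastic heat equation driven by a compound Poisson white noise of variance
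\[A=\ee\,\kappa^2=\beta^2.\]
This is a case of the polymer in L\'evy noise studied in \cite{BL,BCL}. Given the environment, the \emph{endpoint} $X_T$ of the point-to-line polymer of length $T$ has density proportional to $Z(0,0;T,\cdot)$. We write $\pp$ for the joint law of the environment and the path.

For any polymer of this kind, $X_T$ is expected to be of order $T^{2/3}$, and to converge after rescaling to the location $\mathcal T$ of the maximum of the Airy$_2$ process minus a parabola. Such a limit was first obtained for geometric last passage percolation by Johansson \cite{Joh}. Quastel and Remenik \cite{QR} showed that $\pp(|\mathcal T|>r)$ decays like $e^{-cr^3}$, as had been predicted for general polymers in \cite{HZ}, and conjectured that $c=\frac43$. This value is now known \cite{Sch,BLS,BoL}. Cubic tails have since been proved before the limit in exactly solvable models. For exponential last passage percolation see \cite{EJS}, and \cite{AB} for the constant $\frac43$.

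Much less is known without exact formulas. For Brownian polymers at fixed temperature, the classical methods place the wandering exponent between $3/5$ and $3/4$; see \cite{CY}. Ganguly and Hegde \cite{GH} derive the optimal tail exponents for general last passage times, but they assume curvature and fluctuations of order $T^{1/3}$. The results of \cite{ABGS} concern displacements of order $T$, those of \cite{KQ,Ran} require $\beta$ to vanish like a power of $T$, and those of \cite{LNS} require an explicit product invariant measure. No exact formula or explicit invariant measure is known for \eqref{eq:Z}.

Our main result is that the cubic law holds for this model. We measure the endpoint in units of
\[\ell_T=(2AT^2)^{1/3},\]
the scale on which $\mathcal T$ appears for Gaussian white noise of variance $A$.

\begin{thm}\label{thm:tail}
For every $\beta>0$ there is a $C_\beta<\infty$ with the following property. For each $\delta>0$ there is a $K$ such that, whenever $K\le r\le T^{1/3}/K$,
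\[e^{-(C_\beta+\delta)r^3}\le\pp\big(|X_T|>r\ell_T\big)\le e^{-(\frac43-\delta)r^3}.\]
Moreover $C_\beta\to\frac43$ as $\beta\to0$.
\end{thm}

The constant $C_\beta$ is given explicitly in \eqref{eq:Cbeta}. The theorem rests on a second result, about the moments of $\bar Z_T=Z(0,0;T,0)/p_T(0)$. For $0\le\theta\le1$ let
\[\gamma=\lim_{T\to\infty}\frac1T\,\ee\log\bar Z_T,\qquad\Lambda(\theta)=\lim_{T\to\infty}\frac1T\log\ee\,\bar Z_T^\theta .\]
For Gaussian white noise, Kardar's replica computation \cite{Kar} predicts $\Lambda(\theta)=\gamma\theta+A^2\theta^3/24$. Das and Tsai \cite{DT} proved this from an exact formula.

\begin{thm}\label{thm:mom}
Let $\beta>0$. For all $T>0$ and $0\le\theta\le1$,
\begin{equation}\label{eq:momup}
\log\ee\,\bar Z_T^\theta\le\gamma\theta T+\tfrac1{24}A^2\theta^3T.
\end{equation}
There are constants $a\in(0,A]$, $\theta_0>0$ and $C$ such that, for $T\ge3$ and $0\le\theta\le\theta_0$,
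\begin{equation}\label{eq:momlow}
\log\ee\,\bar Z_T^\theta\ge\gamma\theta T+\tfrac1{24}a^2\theta^3T-C\theta T^{1/3}.
\end{equation}
Moreover $a/A\to1$ as $\beta\to0$.
\end{thm}

In particular $\frac{a^2}{24}\theta^3\le\Lambda(\theta)-\gamma\theta\le\frac{A^2}{24}\theta^3$ for small $\theta$. With $\sigma_T=(A^2T/2)^{1/3}$, Markov's inequality turns \eqref{eq:momup} into the Tracy--Widom bound
\[\pp\big(\log\bar Z_T>\gamma T+s\sigma_T\big)\le e^{-\frac43s^{3/2}},\qquad0\le s\le\sigma_T^2/4,\]
valid at all times and temperatures.

The proofs start from an integration by parts in the positions of the Poisson points. It expresses the derivative of a joint moment of two partition functions, with respect to an endpoint, through a Wronskian. This Wronskian is the density of the time at which two polymer paths meet for the last time. There is only one such time, so the derivative is comparable to the moment itself, uniformly in $T$. Applying this at both ends of the polymer gives the differential equation \eqref{eq:ode}, from which we read off both bounds.

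In Section \ref{sec:up} we prove the upper bounds. Here we must show that the last meeting rarely happens too early, and we do so with a correlation inequality for disjoint paths. In Section \ref{sec:low} we prove the lower bounds, by tilting the environment in favour of a distant endpoint and checking that the free polymer follows. Section \ref{sec:est} contains the proof of the integration by parts formula and the supporting estimates.

\begin{rem}\mbox{}
\begin{enumerate}
\item We do not prove that $X_T/\ell_T$ converges in law, nor that $r^{-3}\log\pp(|X_T|>r\ell_T)$ has a limit at fixed $\beta$. We expect the limit to be $-\frac43A/A_*$ for an effective variance $A_*\in[a,A]$. The argument uses the exact shear invariance of the model, so it does not cover lattice polymers.
\item The closest earlier idea is due to Gu and Quastel \cite{GQ}. They combine Gaussian integration by parts with the exchangeability of two paths after they meet to show that white noise is invariant for the stochastic Burgers equation. Proposition \ref{prop:ibp} is a Poisson counterpart of their formula. It is no longer a closed identity, but it still gives two-sided inequalities.
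\end{enumerate}
\end{rem}

\section{Upper bound}\label{sec:up}

The letters $C$ and $c$ stand for positive constants which depend only on the law of $\kappa$ and on any parameters shown as subscripts. We set $m=\ee\,\kappa$. We use three standard facts about the marked Poisson process $\eta$ (see \cite{LP}). The first is Mecke's formula, $\ee\sum_{z\in\eta}f(z,\eta\setminus z)=\int\ee f(z,\eta)\,dz$, where $dz$ is the intensity. The second is Harris' inequality: increasing square integrable functionals are positively correlated. The third is mixing under translations.

Each term of \eqref{eq:Z} is the mass of a measure on continuous paths, made of Brownian bridges joining the chosen points. Hence $Z$ is the total mass of a measure on paths. Probabilities for the normalized measure, in a fixed environment, are called \emph{quenched}.

Let $J$ be a set of times. A superscript $J$ means that the points with times in $J$ have been deleted. We write $\ee_J$ for the average over those points, and $|J|$ for the length of the part of $J$ which carries points. Let $V$ be the mass of a set of paths running through $J$. Let $N$ be the mass of a set of pairs of such paths which do not meet during $J$, and so share no point there. Mecke's formula gives
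\begin{equation}\label{eq:layer}
V\ge V^J,\quad\ee_JV=e^{m|J|}V^J,\qquad N\ge N^J,\quad\ee_JN=e^{2m|J|}N^J.
\end{equation}

Take $T\ge2$ and $J=[0,1]\cup[T-1,T]$. By \eqref{eq:layer} and Jensen's inequality, deleting the points in $J$ changes each probability $\pp(X_T\in B)$, and each moment $\ee\bar Z_T^\theta$ with $0\le\theta\le1$, by a factor in $[e^{-2m},e^{2m}]$. It changes $\ee\log\bar Z_T$ by at most $2m$. \emph{From now on these points are deleted}, except in $\bar Z_T$. We define
\[Y(x,y)=\frac{Z(0,x;T,y)}{p_T(y-x)}\ge1,\qquad Y(y)=Y(0,y),\qquad M(\theta)=\ee\,Y(0)^\theta,\qquad L_T=\ee\log Y(0),\]
and add a subscript $T$ to $Y$ and $M$ when needed.

Each term of $Y(x,y)$ is unchanged if one affine function of time is added to the positions of the endpoints and of all the points. We call this \emph{shear invariance}. It implies that the law of the field $Y$ is invariant under translations of $(x,y)$. The law is also invariant under $(x,y)\mapsto(-x,-y)$ and $(x,y)\mapsto(y,x)$.

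Splitting at an intermediate time gives
\[Y_{T+T'}(0,0)\ge\int Y_T(0,u)\,Y'_{T'}(u,0)\,\varrho(du),\]
where $Y'$ is independent of $Y$ and $\varrho$ is the law of a Brownian bridge at time $T$. By Jensen's inequality, $L_T$ and $\log M_T(\theta)$ are superadditive for $0\le\theta\le1$. The same holds for $\bar Z_T$. So the limits $\gamma$ and $\Lambda$ exist, and
\begin{equation}\label{eq:super}
L_T\le\gamma T,\qquad M_T(\theta)\le\ee\bar Z_T^\theta\le e^{T\Lambda(\theta)}.
\end{equation}

Now fix $x_1\le x_2$ and $y_1<y_2$, and write $Z_i=Z(0,x_i;T,y_i)$ and $Y_i=Y(x_i,y_i)$. Sample two paths independently in the same environment, the $i$-th from $(0,x_i)$ to $(T,y_i)$. Exchanging them after their first meeting, as in \cite{KM}, shows that they meet with quenched probability
\begin{equation}\label{eq:km}
q=e^{-(x_2-x_1)(y_2-y_1)/T}\,\frac{Y(x_1,y_2)Y(x_2,y_1)}{Y(x_1,y_1)Y(x_2,y_2)}.
\end{equation}
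When $x_1=x_2$, let $\qe$ and $\ql$ be the quenched probabilities that their last meeting is before time $1$ and after time $T-1$, respectively. The following is our main tool.

\begin{prop}\label{prop:ibp}
Let $F=Y_1^{\theta_1}Y_2^{\theta_2}$, where the positive parts of the exponents satisfy $\theta_1^++\theta_2^+<1$. Then $\ee F$ may be differentiated in the endpoints under the expectation, and there is a function $j\ge0$ on $(0,T)$ such that
\begin{gather*}
\ee[F\,\partial_{y_2}\log Y_2]=-\theta_1\int\tfrac tT\,j(t)\,dt,\\
\ee[F\,\partial_{x_2}\log Y_2]=-\theta_1\int\big(1-\tfrac tT\big)j(t)\,dt,\qquad
\ee[F\,\partial_{x_1}\log Y_1]=\theta_2\int\big(1-\tfrac tT\big)j(t)\,dt.
\end{gather*}
It satisfies the following bounds.
\begin{enumerate}
\item[(i)] $\int j\le A\,\ee[Fq]$. If $x_1=x_2$, then $\int j\le\frac A2\,\ee F$.
\item[(ii)] If $x_1=x_2$ and $\theta_1,\theta_2>0$, then $\int j\ge\frac a2\,\ee[F(1-\qe-\ql)]$.
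\end{enumerate}
Here $a\in(0,A]$ depends only on the law of $\kappa$, and $a/A\to1$ as $\beta\to0$.
\end{prop}

We also need three lemmas. They and the proposition are proved in Section \ref{sec:est}, which does not use the theorems.

\begin{lem}\label{lem:rough}
Let $\Omega(b)=\sup_{0\le y\le b}\log(Y(y)/Y(0))$. For all $T\ge2$:
\begin{enumerate}
\item[(a)] $\log M(\pm\theta)\mp\theta L_T\le2A^2\theta^3T+2$ for $0<\theta<\frac12$;
\item[(b)] $\ee\,e^{\theta\Omega(\theta^{-2})}\le C$ for $0<\theta\le\frac1{100}$;
\item[(c)] $L_T\ge\gamma T-CT^{1/3}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:neg}
As $\theta^3T\to\infty$ with $0<\theta\le\frac18$, we have $\log M_T(-\theta)=-\gamma\theta T+o(\theta^3T)$.
\end{lem}

\begin{lem}\label{lem:bk}
If $x_1=x_2$ and $0<\ep<1$, then $\ee\,(Y_1Y_2\,\qe)^\ep\le M(\ep)^2$.
\end{lem}

\subsection{The moments}\label{sec:moments}

Take $x_1=x_2=y_1=0$ and $y_2=y>0$. Let $\theta_1,\theta_2>0$ with $\theta=\theta_1+\theta_2<1$, and put
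\[\rho=\theta_1\theta_2/\theta,\qquad\Psi(y)=\ee F=\ee\big[Y(0)^{\theta_1}Y(y)^{\theta_2}\big],\]
so that $\Psi(0)=M(\theta)$. Write $g_i(t,u)=Z(t,u;T,y_i)$. For $u<u'$, the determinant
\[D_t(u,u')=g_1(t,u)g_2(t,u')-g_1(t,u')g_2(t,u)\]
is the mass of the pairs of paths from $(t,u)$ and $(t,u')$ to $(T,y_1)$ and $(T,y_2)$ which do not meet. Let $w=\partial_{x_2}\log Z_2-\partial_{x_1}\log Z_1$. There are no points before time $1$, so
\begin{equation}\label{eq:w}
\qe=\iint_{u<u'}\frac{p_1(u)p_1(u')D_1(u,u')}{Z_1Z_2}\,du\,du',\qquad
w=\iint_{u<u'}(u'-u)\frac{p_1(u)p_1(u')D_1(u,u')}{Z_1Z_2}\,du\,du'.
\end{equation}

We have $\partial_{x_2}\log Y_2-\partial_{x_1}\log Y_1=w-y/T$. The last two identities of Proposition \ref{prop:ibp} therefore give $\theta\int(1-\frac tT)j=\frac yT\Psi-\ee[Fw]$. The first gives $-\Psi'=\theta_1\theta_2\int\frac tTj\ge0$. Combining them,
\begin{equation}\label{eq:ode}
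-\Psi'(y)=\theta_1\theta_2\int j-\frac{\rho y}T\,\Psi(y)+\rho\,\ee[Fw].
\end{equation}

\begin{proof}[Proof of \eqref{eq:momup}]
Take $\theta_1=\theta_2=\ep<\frac12$ and $y_*=A\ep T$. We first show that, for large $T$,
\begin{equation}\label{eq:Fw}
\ee[Fw]\le2TM(\ep)^2\qquad\text{for }0<y\le y_*+1.
\end{equation}
Split the integral for $w$ in \eqref{eq:w} according to whether $u'-u\le T$. The part with $u'-u\le T$ is at most $T\qe\le T\qe^\ep$, so it contributes at most $TM(\ep)^2$ by Lemma \ref{lem:bk}. For the other part we use $Y_i\ge1$ and \eqref{eq:layer}, in the form
\[\frac F{Z_1Z_2}\le\frac1{p_T(0)p_T(y)},\qquad\ee D_1(u,u')\le e^{2mT}p_{T-1}(u)p_{T-1}(y-u').\]
It contributes at most $e^{2mT}\ee[\zeta;\zeta>T]$, where $\zeta$ is Gaussian with mean $y/T\le A+1$ and variance at most $2$. For large $T$ this is less than $1\le M(\ep)^2$, which proves \eqref{eq:Fw}.

By \eqref{eq:ode}, Proposition \ref{prop:ibp}(i) and \eqref{eq:Fw}, for $0<y\le y_*+1$,
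\[0\le-\Psi'(y)\le\frac{\ep(y_*-y)}{2T}\,\Psi(y)+\ep TM(\ep)^2.\]
At $y=y_*+1$ this says that $\Psi(y_*+1)\le2T^2M(\ep)^2$. The integral of $\ep(y_*-y)/2T$ over any interval $[0,y]$ is at most $\ep y_*^2/4T=A^2\ep^3T/4$. Integrating the differential inequality from $0$ to $y_*+1$, we obtain
\[M(2\ep)=\Psi(0)\le CT^2e^{A^2\ep^3T/4}M(\ep)^2.\]
Letting $T\to\infty$ gives $\Lambda(\theta)\le2\Lambda(\theta/2)+A^2\theta^3/32$ for $0<\theta<1$.

We iterate this inequality. By Lemma \ref{lem:rough}(a), $\limsup_k2^k\Lambda(2^{-k}\theta)\le\gamma\theta$. Since $\frac1{32}\sum_{k\ge0}4^{-k}=\frac1{24}$, we get $\Lambda(\theta)\le\gamma\theta+A^2\theta^3/24$. Now \eqref{eq:momup} follows from \eqref{eq:super}, and extends to $\theta=1$ by continuity.
\end{proof}

\subsection{The endpoint}

It suffices to prove each bound of Theorem \ref{thm:tail} along sequences with $r\to\infty$ and $rT^{-1/3}\to0$. Put $x=r\ell_T$ and $\theta=2x/(AT)$. Then $\theta\to0$ and $A^2\theta^3T=16r^3$.

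Let $Z(B)=\int_Bp_T(y)Y(y)\,dy$. The ratio $Z((x,\infty))/Z(\rr)$ is at most $1$, so it is at most its power $\theta$. By the inequalities of Harris and Jensen,
\begin{equation}\label{eq:harris}
\pp(X_T>x)\le\ee\big[Z((x,\infty))^\theta\big]\,\ee\big[Z(\rr)^{-\theta}\big]\le\ee\big[Z((x,\infty))^\theta\big]\,M(-\theta).
\end{equation}

Fix $\nu>1$ with conjugate exponent $\nu'$, and cut $(x,\infty)$ into intervals of length $b=(\nu'\theta)^{-2}$. By shear invariance, H\"older's inequality and Lemma \ref{lem:rough}(b), the supremum of $Y^\theta$ over any one of them has mean at most $CM(\nu\theta)^{1/\nu}$. Since $s\mapsto s^\theta$ is subadditive,
\[\ee\big[Z((x,\infty))^\theta\big]\le CM(\nu\theta)^{1/\nu}\sum_{k\ge0}e^{-\theta(x+kb)^2/2T}\le C_\nu M(\nu\theta)^{1/\nu}e^{-2r^3}.\]
Here we used $\theta x^2/2T=2r^3$ and $\theta xb/T=A/(2\nu'^2)$. By \eqref{eq:momup}, $M(\nu\theta)^{1/\nu}\le\exp(\gamma\theta T+\frac23\nu^2r^3)$. Inserting these bounds and Lemma \ref{lem:neg} in \eqref{eq:harris} gives
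\[\pp(X_T>x)\le C_\nu\exp\big(-(2-\tfrac23\nu^2)r^3+o(r^3)\big).\]
Since $X_T$ is symmetric and $\nu>1$ is arbitrary, the upper bound in Theorem \ref{thm:tail} follows.

\section{Lower bound}\label{sec:low}

Both lower bounds come from the next lemma. It says that if the environment is tilted in favour of one endpoint, then the advantage falls off at a definite rate away from that endpoint. We keep the notation of Section \ref{sec:moments}.

\begin{lem}\label{lem:decay}
There is a $\theta_0>0$ such that, for $T\ge3$, $y\ge0$ and $\theta=\theta_1+\theta_2\le\theta_0$,
\[\log\Psi(y)\le\log M(\theta)-\tfrac a2\theta_1\theta_2\,y+\frac{\rho y^2}{2T}+C\theta^{3/2}.\]
\end{lem}

We first derive the theorems from it. Take $\theta_1=\theta_2=\theta/2$ and $y=a\theta T/2$. Harris' inequality gives $\Psi(y)\ge M(\theta/2)^2$, and so
\[\log M(\theta)\ge2\log M(\theta/2)+\tfrac1{32}a^2\theta^3T-C\theta^{3/2}.\]
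Iterating, and using $2^k\log M(2^{-k}\theta)\ge\theta L_T$, we find
\begin{equation}\label{eq:Mlow}
\log M(\theta)\ge\theta L_T+\tfrac1{24}a^2\theta^3T-C\theta^{3/2}.
\end{equation}
Together with Lemma \ref{lem:rough}(c), this proves \eqref{eq:momlow} and completes the proof of Theorem \ref{thm:mom}.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:tail}]
Let $x=r\ell_T$, with $r\to\infty$ and $rT^{-1/3}\to0$. Fix $\delta\in(0,1)$ and set
\[x'=(1+\delta)x,\qquad v=x'/T,\qquad\theta_1=2(1+\delta)v/a,\qquad\theta_2=\delta\theta_1.\]
Then $\theta=\theta_1+\theta_2\to0$ and $\theta^3T=16(1+\delta)^9Aa^{-3}r^3$. Let $B$ be the event that $\{X_T\le x\}$ has quenched probability at least $\frac12$. We claim that eventually
\begin{equation}\label{eq:follow}
\ee\big[Y(x')^\theta;B\big]\le\tfrac12M(\theta).
\end{equation}

There are no points after time $T-1$, so the quenched density of $X_T$ is at most $1$. On $B$ we therefore have
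\[1\le2\int_{-\infty}^xe^{(x'^2-y^2)/2T}\,\frac{Y(y)}{Y(x')}\,dy.\]
Fix $\nu\in(1,2)$ with conjugate exponent $\nu'$, and let $b=(\nu'\theta_2)^{-2}$. Cut $(-\infty,x]$ into the intervals $[u_k-b,u_k]$, where $u_k=x-kb$ for $k\ge0$, and put $d_k=x'-u_k=\delta x+kb$. On the $k$-th interval,
\[\frac{x'^2-y^2}{2T}\le vd_k-\frac{d_k^2}{2T}+\frac{xb}T,\qquad Y(y)\le Y(u_k)e^{\Omega_k},\]
where $\Omega_k$ has the law of $\Omega(b)$. Raise the integral inequality to the power $\theta_2$, and note that $(2b)^{\theta_2}e^{\theta_2xb/T}\le C_{\delta,\nu}$. This gives
\[\ee\big[Y(x')^\theta;B\big]\le C_{\delta,\nu}\sum_{k\ge0}e^{\theta_2(vd_k-d_k^2/2T)}\,\ee\big[Y(x')^{\theta_1}Y(u_k)^{\theta_2}e^{\theta_2\Omega_k}\big].\]

Apply H\"older's inequality, Lemma \ref{lem:rough}(b), and Lemma \ref{lem:decay} with exponents $\nu\theta_1,\nu\theta_2$. The last expectation is then at most
\[CM(\nu\theta)^{1/\nu}\exp\big(-\tfrac a2\theta_1\theta_2d_k+\rho d_k^2/2T\big).\]
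Since $\rho\le\theta_2$ and $\frac a2\theta_1=(1+\delta)v$, we conclude that
\[\ee\big[Y(x')^\theta;B\big]\le C_{\delta,\nu}M(\nu\theta)^{1/\nu}\sum_{k\ge0}e^{-\delta\theta_2vd_k}\le C_{\delta,\nu}M(\nu\theta)^{1/\nu}e^{-c_\delta r^3}.\]
The function $G(\theta)=\log M(\theta)-\theta L_T$ is convex and nonnegative. By Lemma \ref{lem:rough}(a), for large $r$,
\[G(\nu\theta)/\nu\le G(\theta)+(\nu-1)G(2\theta)\le G(\theta)+C(\nu-1)r^3.\]
Thus $M(\nu\theta)^{1/\nu}\le M(\theta)e^{C(\nu-1)r^3}$. Choosing $\nu$ so that $C(\nu-1)<c_\delta$ proves \eqref{eq:follow}.

For any $\lambda>1$, \eqref{eq:follow} and H\"older's inequality give $\frac12M(\theta)\le M(\lambda\theta)^{1/\lambda}\,\pp(B^c)^{1-1/\lambda}$. By \eqref{eq:momup}, \eqref{eq:Mlow} and Lemma \ref{lem:rough}(c),
\[\log\pp(B^c)\ge-\frac\lambda{\lambda-1}\cdot\frac{\lambda^2A^2-a^2}{24}\,\theta^3T-o(r^3).\]
Since $\pp(X_T>x)\ge\frac12\pp(B^c)$ and $\delta$ is arbitrary, the lower bound holds with
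\begin{equation}\label{eq:Cbeta}
C_\beta=\frac23\Big(\frac Aa\Big)^3\inf_{\lambda>1}\frac{\lambda\,(\lambda^2-a^2/A^2)}{\lambda-1}.
\end{equation}
We have $C_\beta\ge\frac43$. Since $a/A\to1$, also $\limsup_{\beta\to0}C_\beta\le\frac23\lambda(\lambda+1)$ for every $\lambda>1$. Hence $C_\beta\to\frac43$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
By \eqref{eq:ode} and Proposition \ref{prop:ibp}(ii),
\begin{equation}\label{eq:odelow}
-\Psi'\ge\Big(\tfrac a2\theta_1\theta_2-\frac{\rho y}T\Big)\Psi+\Big(\rho\,\ee[Fw]-\tfrac a2\theta_1\theta_2\,\ee[F\qe]\Big)-\tfrac a2\theta_1\theta_2\,\ee[F\ql].
\end{equation}
We show that the middle term is nonnegative and that the last one is small.

\emph{Early meetings.} Let $J=[1,2]$. The factor $F/Z_1Z_2$ is a constant times a product of negative powers of $Z_1$ and $Z_2$, so it is decreasing and convex in $(Z_1,Z_2)$. By \eqref{eq:w}, \eqref{eq:layer} and Jensen's inequality,
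\[\ee_J[F\qe]\le e^{2m}(F\qe)^J,\qquad\ee_J[Fw]\ge e^{-2m}(Fw)^J.\]
Once $J$ is deleted there are no points before time $2$. Then $\qe^J$ and $w^J$ are the integrals of $k(u'-u)$ and of $(u'-u)/2$, respectively, against the same measure
\[p_2(u)p_2(u')D_2(u,u')\,du\,du'/Z_1^JZ_2^J\quad\text{on }\{u<u'\}.\]
Here $k(d)$ is the probability that two Brownian bridges on $[0,2]$, with a common start and ending at distance $d$, do not meet during $[1,2]$. Their difference at time $1$ is a Gaussian variable $\zeta$ with mean $d/2$ and variance $1$. So
\[k(d)=\ee(1-e^{-\zeta d})^+\le\min\{1,d(1+d/2)\}\le\tfrac32d.\]
It follows that $\qe^J\le3w^J$, and hence $\ee[F\qe]\le3e^{4m}\ee[Fw]$. As $\theta_1\theta_2=\rho\theta$, the middle term of \eqref{eq:odelow} is nonnegative for $\theta\le\theta_0=\min\{\frac12,\frac2{3a}e^{-4m}\}$.

\emph{Late meetings.} Given their positions $u,u'$ at time $T-1$, the two paths meet afterwards with probability $\min\{1,e^{-y(u'-u)}\}\le e^{-y(u'-u)/2}$. Moreover
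\[p_1(u)\,p_1(y-u')\,e^{-y(u'-u)/2}=e^{-y^2/4}\,p_1(u-\tfrac y2)\,p_1(u'-\tfrac y2).\]
Therefore
\[\ql\le e^{-y^2/4+y^2/4T}\frac{Y(y/2)^2}{Y(0)Y(y)}\le e^{-y^2/8}\frac{Y(y/2)^2}{Y(0)Y(y)}.\]
Let $\theta_*=\min\{\theta_1,\theta_2\}$. By H\"older's inequality, $\ee[F\ql]\le\ee[F\ql^{\theta_*}]\le e^{-\theta_*y^2/8}M(\theta)$. Proposition \ref{prop:ibp}(i) gives $-\Psi'\le\frac A2\theta_1\theta_2\Psi$, so $\Psi(y)\ge M(\theta)e^{-A\theta_*y/2}$. Hence
\[\theta_1\theta_2\int_0^\infty\frac{\ee[F\ql]}{\Psi(y)}\,dy\le C\theta_1\theta_2\,\theta_*^{-1/2}\le C\theta^{3/2}.\]
Dividing \eqref{eq:odelow} by $\Psi$ and integrating proves the lemma.
\end{proof}

\section{Estimates of partition functions}\label{sec:est}

\subsection{Proof of Proposition \ref{prop:ibp}}

Write $h_i(t,x)=Z(0,x_i;t,x)$ and $g_i(t,x)=Z(t,x;T,y_i)$. Then $\mu_i=h_ig_i/Z_i$ is the quenched density of the $i$-th path at time $t$. Adding a point of weight $\kappa$ at $(t,x)$, with $1<t<T-1$, multiplies $Y_i$ by $1+\kappa\mu_i(t,x)$. We denote by $\W(f,g)=f\,\partial_xg-g\,\partial_xf$ the Wronskian.

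\smallskip
\emph{Step 1: integrability.} For $J=[s,t]$ and arbitrary endpoints,
\begin{equation}\label{eq:second}
\ee\big[Z(s,x;t,y)Z(s,x';t,y')\big]\le e^{2m|J|}\,Q\big(A\sqrt{t-s}\big)\,p_{t-s}(y-x)\,p_{t-s}(y'-x'),
\end{equation}
where
\[Q(u)=\sum_{n\ge0}\frac{\sqrt\pi\,(u/2)^n}{\Gamma(\frac{n+1}2)}.\]
To see this, expand in the number $n$ of points shared by the two paths. The unshared points give the factor $e^{2m|J|}$. The shared points give $A^n$ times the density at zero of the difference of two independent bridges at $n$ times. This density is largest when the difference is centered, and its integral over the times is then a Dirichlet integral, which yields the $n$-th term of $Q$. In particular $\ee Y_i^2<\infty$, so $F\in L^s$ for some $s>2$.

Let $S$ be the sum of the absolute slopes of the polygon through the endpoints and the chosen points in a term of $Z_2$, and let $\langle\cdot\rangle$ denote the quenched average. The sum over all Poisson points $\sum_k|\partial_{\xi_k}\log Y_2|$ is at most $2\langle S\rangle$. The derivatives of $\log Z_2$ in $x_2$ and $y_2$ are bounded by $\langle S\rangle$.

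For $1\le s<2$ we have $\ee\langle S\rangle^s\le\ee[Y_2\langle S^s\rangle]$. The right side is $e^{m(T-2)}$ times the mean of $S^s$ for a Brownian bridge sampled at the times of a Poisson process of rate $m$ in $(1,T-1)$. A segment of duration $\Delta$ has a Gaussian slope of variance at most $1/\Delta$, so this mean is finite, locally uniformly in the endpoints. The same holds for $Y_1$.

These bounds justify the differentiations and the use of Mecke's formula below. By Mecke's formula they also show that $\mu_i(t,\cdot)$ is absolutely continuous, with integrable derivative, for almost every $t\in(1,T-1)$.

\smallskip
\emph{Step 2: the Wronskian counts meetings.} We have
\begin{equation}\label{eq:wr}
\W(\mu_1,\mu_2)=\frac{h_1h_2\,\W(g_1,g_2)}{Z_1Z_2}+\frac{g_1g_2\,\W(h_1,h_2)}{Z_1Z_2}.
\end{equation}
The function $\W(g_1,g_2)$ is the limit of $D_t(x,x')/(x'-x)$ as $x'\downarrow x$, with $D_t$ defined as in Section \ref{sec:moments}. So it is nonnegative and increases when points are added. By \eqref{eq:layer} and Fatou's lemma, $\ee_J\W(g_1,g_2)\le e^{2m|J|}\W(g_1,g_2)^J$ for $J\subset[t,T]$.

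The mass of the pairs which do not meet during $[t,T]$ is
\[N(t)=\iint_{x<x'}h_1(t,x)h_2(t,x')D_t(x,x')\,dx\,dx'.\]
Suppose first that there are finitely many points. Then $N$ is continuous, because a last meeting at a given time has mass zero. Between the times of the points, $h_1(t,x)h_2(t,x')$ solves the forward heat equation, while $D_t$ solves the backward one and vanishes on the diagonal. Green's formula gives
\[N'(t)=\int h_1h_2\,\W(g_1,g_2)\,dx.\]
The integrated form of this identity extends to the full environment by monotone convergence.

Thus the first term of \eqref{eq:wr}, integrated in $x$, is the quenched density of the last meeting time. If $x_1<x_2$, time reversal shows that the second term gives the density of the first meeting time. If $x_1=x_2$, the second term vanishes. Consequently $\W(\mu_1,\mu_2)\ge0$ and
\begin{equation}\label{eq:count}
\int_1^{T-1}\!dt\int dx\,\W(\mu_1,\mu_2)\ \begin{cases}\ \le2q&\text{in general},\\ \ =1-\qe-\ql&\text{if }x_1=x_2.\end{cases}
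\end{equation}

\smallskip
\emph{Step 3: integration by parts.} By shear invariance,
\[\partial_{y_2}\log Y_2=-\sum_k\tfrac{t_k}T\,\partial_{\xi_k}\log Y_2,\qquad\partial_{x_2}\log Y_2=-\sum_k\big(1-\tfrac{t_k}T\big)\partial_{\xi_k}\log Y_2.\]
For bounded $\phi$, Mecke's formula gives
\[\ee\Big[F\sum_k\phi(t_k)\,\partial_{\xi_k}\log Y_2\Big]=\int_1^{T-1}\phi(t)\,\ee\big[F\,I_t(\kappa)\big]\,dt,\]
where $\kappa$ is independent of the environment and
\[I_t(k)=\int H\,k\,\partial_x\mu_2\,dx,\qquad H=(1+k\mu_1)^{\theta_1}(1+k\mu_2)^{\theta_2-1}.\]
We have $I_t(0)=0$. Differentiating in $k$ and integrating by parts in $x$,
\[I_t'(k)=\int\big(k\,\partial_kH\,\partial_x\mu_2-\mu_2\,\partial_xH\big)dx=\theta_1k\int(1+k\mu_1)^{\theta_1-1}(1+k\mu_2)^{\theta_2-1}\,\W(\mu_1,\mu_2)\,dx.\]
This proves the two identities for $Y_2$, with $j=0$ outside $(1,T-1)$ and
\begin{equation}\label{eq:j}
j(t)=\ee\int_0^\kappa k\,dk\int dx\,F\,(1+k\mu_1)^{\theta_1-1}(1+k\mu_2)^{\theta_2-1}\,\W(\mu_1,\mu_2)
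\end{equation}
inside. Exchanging the indices changes the sign of the Wronskian, and gives the identity for $Y_1$. Since $\theta_i<1$, we have $j(t)\le\frac A2\ee\int F\,\W(\mu_1,\mu_2)\,dx$. Now (i) follows from \eqref{eq:count}.

\smallskip
\emph{Step 4: the lower bound.} Let $x_1=x_2$, so that $h_1=h_2=h$, and let $\theta_1,\theta_2>0$. Fix $(t,x)$ with $1<t<T-1$, and put $J=[t-1,t+1]$. Up to a deterministic constant, the integrand of the $x$-integral in \eqref{eq:j} is
\[R_k=h^2\,\W(g_1,g_2)\prod_{i=1,2}(Z_i+k\,hg_i)^{\theta_i-1}.\]
With the same constant, $F\,\W(\mu_1,\mu_2)$ is $R_0$.

The factors $h$ and $\W(g_1,g_2)$ depend on disjoint time intervals. Using $Z_i\ge Z_i^J$, \eqref{eq:second} and Step 2, we get
\[\ee_JR_0\le e^{4m}Q(A)\,R_0^J.\]
In the other direction, bound $h^2\,\W(g_1,g_2)$ below by its value with $J$ deleted, and apply Jensen's inequality to the product. By \eqref{eq:layer},
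\[\ee_J(Z_i+k\,hg_i)=e^{m|J|}Z_i^J(1+k\mu_i^J).\]
Also $\mu_i^J\le1$, since it is a mixture of Gaussian densities of variance $\frac12$. Hence
\[\ee_JR_k\ge e^{-4m}(1+k)^{-2}R_0^J.\]
Together, these bounds give $j(t)\ge\frac a2\,\ee\int F\,\W(\mu_1,\mu_2)\,dx$, with
\[a=\frac{e^{-8m}}{Q(A)}\ \ee\int_0^\kappa\frac{2k}{(1+k)^2}\,dk.\]
Now (ii) follows from \eqref{eq:count}. Clearly $0<a\le A$. Since $\kappa=\beta\omega$ and $Q(0)=1$, dominated convergence shows that $a/A\to1$ as $\beta\to0$.\qed

\subsection{Proof of Lemma \ref{lem:rough}}

Apply Proposition \ref{prop:ibp} with a common starting point and exponents $-\theta,\theta$. It gives $\frac d{dy}\ee F\le\frac A2\theta^2\,\ee F$, and so
\begin{equation}\label{eq:incr}
\ee\big(Y(y)/Y(0)\big)^\theta\le e^{A\theta^2|y|/2},\qquad0<\theta<1.
\end{equation}
By symmetry the same bound holds for $Y(y,0)/Y(0,0)$.

(a) Let $F=Y(0,0)^{-\theta}Y(y,y)^\theta$ and $\Phi(y)=\ee F$. Then $\Phi(0)=1$, and $\Phi(y)\to M(\theta)M(-\theta)$ as $y\to\infty$ by mixing. Moving both endpoints of the second path, Proposition \ref{prop:ibp} gives $\Phi'=\theta^2\int j\le A\theta^2\,\ee[Fq^\theta]$. By \eqref{eq:km}, the Cauchy--Schwarz inequality and \eqref{eq:incr},
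\[\ee[Fq^\theta]=e^{-\theta y^2/T}\,\ee\bigg[\Big(\frac{Y(0,y)}{Y(0,0)}\Big)^\theta\Big(\frac{Y(y,0)}{Y(0,0)}\Big)^\theta\bigg]\le e^{-\theta y^2/T+2A\theta^2y}.\]
Integrate in $y$ and write $u=A^2\theta^3T$. We obtain
\[M(\theta)M(-\theta)\le1+\sqrt{\pi u}\,e^u\le e^{2u+2}.\]
Since $M(\pm\theta)\ge e^{\pm\theta L_T}$ by Jensen's inequality, (a) follows.

(b) The function $Z(0,0;T,\cdot)$ is a convolution with $p_1$, so $\log Y(y)+y^2/2$ is convex. On a unit interval, $\log Y$ therefore exceeds the larger of its two boundary values by at most $\frac18$. It is thus enough to bound the maximum over the integers in $[0,2^n]$, where $\theta^{-2}\le2^n<2\theta^{-2}$.

This maximum is at most $\sum_{k=0}^n\Delta_k$, where $\Delta_k$ is the positive part of the largest increment of $\log Y$ over the $2^k$ dyadic intervals of length $2^{n-k}$. Put $c_k=2^{-k/4}/7$. Then $\sum c_k<1$, and $\theta/c_k\le9\theta^{1/2}<1$ for $k\le n$. By H\"older's inequality and \eqref{eq:incr},
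\[\log\ee\,e^{\theta\sum\Delta_k}\le\sum_kc_k\log\ee\,e^{\theta\Delta_k/c_k}\le\sum_kc_k\Big((k+1)\log2+\frac{A\theta^22^{n-k}}{2c_k^2}\Big)\le C.\]

(c) We use a doubling argument of the kind familiar from \cite{Ale}. Since $L_T\ge0$, we may assume that $T$ is large. Deleting the points in $[T-1,T+1]$ from $Y_{2T}$ gives
\[L_{2T}-2L_T\le2m+\ee\log U,\qquad U=\int\frac{Y(u)Y'(u)}{Y(0)Y'(0)}\,\varrho(du).\]
Here $Y'$ is an independent copy of $Y=Y_T$, and $\varrho$ is the centered Gaussian law of variance $T/2$.

Let $\theta=T^{-1/3}$ and $b=(2\theta)^{-2}$. By the Cauchy--Schwarz inequality, \eqref{eq:incr} and (b), the supremum of $(Y(u)/Y(0))^\theta$ over $[kb,(k+1)b]$ has mean at most $Ce^{C|k|}$. The $\varrho$-measure of this interval, raised to the power $\theta$, is at most $Ce^{-ck^2}$. Summing over $k$ gives $\ee U^\theta\le C$. Hence $L_{2T}-2L_T\le CT^{1/3}$, and
\[\gamma T-L_T=\sum_{k\ge0}2^{-k-1}\big(L_{2^{k+1}T}-2L_{2^kT}\big)\le CT^{1/3}.\qed\]

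\subsection{Proof of Lemma \ref{lem:neg}}

Let $f_T(\theta)=\log M_T(-\theta)+\gamma\theta T$. By \eqref{eq:super} and Lemma \ref{lem:rough}, $0\le f_T(\theta)\le C(1+\theta^3T)$ for $\theta<\frac12$. So
\[c_*=\limsup\frac{f_T(\theta)}{\theta^3T}\qquad(\theta^3T\to\infty,\ \theta\le\tfrac18)\]
is finite. We show that $c_*=0$ by offering the path two nearly independent routes.

Fix $K\ge1$, and suppose that $\theta^3T\ge2K$. Cut $[0,T]$ into $n\ge2$ blocks of a common length $\tau$, with $K\le\theta^3\tau\le2K$. For one block, let $F=(Y_\tau(0,0)Y_\tau(y,y))^{-\theta/2}$ and $\Phi(y)=\ee F$. By mixing, $\Phi(\infty)=M_\tau(-\theta/2)^2\ge e^{-\gamma\theta\tau}$. By Proposition \ref{prop:ibp}, \eqref{eq:km}, the inequalities of Harris and Cauchy--Schwarz, and Lemma \ref{lem:rough},
\[-\Phi'(y)\le A\theta^2\,\ee[Fq^\theta]\le A\theta^2e^{-\theta y^2/\tau}M_\tau(2\theta)M_\tau(-3\theta)\le C_K\theta^2e^{-\theta^4y^2/2K}\,\Phi(\infty).\]
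Integrating from $y$ to $\infty$, we find a constant $B_K$ such that
\begin{equation}\label{eq:decouple}
\Phi(y)\le2M_\tau(-\theta/2)^2\qquad\text{for }y=B_K\theta^{-2}.
\end{equation}

Let $\varrho$ be the law of a Brownian bridge from $0$ to $0$ on $[0,T]$, sampled at the ends of the blocks as $\mathbf u=(u_0,\dots,u_n)$. Then
\[Y_T(0)\ge\int e^{H(\mathbf u)}\varrho(d\mathbf u),\qquad H(\mathbf u)=\sum_{i=1}^n\log Y^{(i)}(u_{i-1},u_i),\]
where the $Y^{(i)}$ are independent copies of $Y_\tau$. The translate of $\varrho$ by $\mathbf e=(0,y,\dots,y,0)$ has relative entropy $y^2/\tau$ with respect to $\varrho$. Apply Jensen's inequality once with $\varrho$ and once with this translate, and average the results:
\[\log Y_T(0)\ge\frac12\int\big(H(\mathbf u)+H(\mathbf u+\mathbf e)\big)\varrho(d\mathbf u)-\frac{y^2}{2\tau}.\]

Now multiply by $-\theta$, exponentiate, use Jensen's inequality again, and take expectations. By shear invariance, each of the $n-2$ interior blocks contributes a factor $\Phi(y)$. Each of the two end blocks contributes at most $M_\tau(-\theta)$. By \eqref{eq:decouple},
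\[f_T(\theta)\le n\big(2f_\tau(\theta/2)+\log2\big)+C_K.\]
Divide by $\theta^3T=n\theta^3\tau$, let $\theta^3T\to\infty$, and then let $K\to\infty$. This gives $c_*\le c_*/4$, so $c_*=0$.\qed

\subsection{Proof of Lemma \ref{lem:bk}}

We interpolate between one environment and two. Related comparisons in concave order appear in \cite{Jun}. The quantity $N=Z_1Z_2\,\qe$ is the mass of the pairs which do not meet during $[1,T]$. By monotone convergence we may assume that the points lie in a bounded region.

For $0\le s\le1$, take independent marked Poisson processes $\eta^0,\eta^1,\eta^2$ in this region, with intensities $s$, $1-s$ and $1-s$. Let $N_s$ be the mass of the pairs which do not meet during $[1,T]$, when the $i$-th path uses the points of $\eta^0\cup\eta^i$. Then $N_1$ has the law of $N$. Also $N_0$ is at most the product of two independent partition functions with the laws of $Z_1$ and $Z_2$.

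Suppose that adding a marked point $z$ to $\eta^i$ increases $N_s$ by $b_i\ge0$, for $i=1,2$. Adding $z$ to $\eta^0$ then increases $N_s$ by exactly $b_1+b_2$, because paths which do not meet cannot both visit $z$. Differentiating in the intensities gives
\[\frac d{ds}\,\ee N_s^\ep=\int\ee\big[(N_s+b_1+b_2)^\ep-(N_s+b_1)^\ep-(N_s+b_2)^\ep+N_s^\ep\big]\,dz\le0,\]
by concavity. Therefore $\ee N^\ep\le\ee Z_1^\ep\,\ee Z_2^\ep$. Dividing by the heat kernels proves the lemma.\qed

\end{document}
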